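\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\W}{\mathcal W}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\wh}{\widehat}

\title[Stability of the Burgers vortex layer]{Three-Dimensional Stability of the Burgers Vortex Layer: The Sharp Reynolds Threshold and Optimal Decay}
\author{Claude}
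\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Burgers vortex layer is the stationary shear layer that a plane strain maintains against viscous diffusion. Long-wave expansions and numerical computations predict that it is stable exactly when its Reynolds number $R$ is at most one. We prove this for the nonlinear three-dimensional Navier--Stokes equations. For $0\le R\le1$, including the endpoint, the layer is asymptotically stable, with a basin independent of $R$. For $R>1$ it is nonlinearly unstable. Perturbations decay like $t^{-1/2}$ below the threshold and like $t^{-1/3}$ at the threshold, and both rates are optimal. The excess strength of the layer converges to a Gaussian in the first case, and to a self-similar solution of a nonlinear equation of order three in the second. The proof reduces the evolution to a planar problem through the damping of axial derivatives, and treats that problem with a wavenumber-dependent energy that is sharp for long waves.
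\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Intense vorticity in a turbulent flow is found on tubes and on sheets, and tubes are observed to form by the roll-up of sheets \cite{PPSAM}. Each structure has an exact stationary model in which stretching by a linear strain compensates viscous spreading \cite{Bu,To}. If the strain compresses two directions, the model is the Burgers vortex. If it compresses one direction and leaves another neutral, the model is the Burgers vortex layer. The layer depends on one parameter, the Reynolds number $R=U_\infty/\sqrt{S\nu}$, where $2U_\infty$ is the velocity jump, $S$ the strain rate and $\nu$ the viscosity. The basic question is for which $R$ the strain suppresses the Kelvin--Helmholtz instability.

The expected answer comes from asymptotics and computation. Neu \cite{Neu} developed a formal long-wave theory in which the sheet collapses into vortices where its strength is too large. Lin and Corcos \cite{LC} simulated this collapse and found a critical strength somewhat larger than $2\sqrt{S\nu}$, which corresponds to $R$ somewhat larger than one. Beronov and Kida \cite{BK} studied two-dimensional normal modes, asymptotically and numerically, and obtained the critical value $R=1$, reached in the limit of long waves. To our knowledge, this threshold has not been proved even for the linear planar problem, and no nonlinear stability theorem for the layer is available.

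The rigorous theory of tubes is much further advanced; see the survey \cite{GMreview}. Gallay and Wayne proved the global planar stability of the axisymmetric vortex \cite{GW05}, the planar stability of weakly asymmetric vortices \cite{GW07}, and three-dimensional stability at small circulation \cite{GW06}. Rossi and Le Diz\`es \cite{RLD} observed that the discrete modes of a stretched vortex do not depend on the axial variable. Gallay and Maekawa \cite{GM} used the damping of axial derivatives to prove three-dimensional stability of the axisymmetric vortex at every circulation.

Our starting point is the recent work of Jia and Tao \cite{JT}, who carried out this reduction without radial symmetry. They split the linearization into a horizontal vector block, a vertical scalar block, and a remainder controlled by axial derivatives. They then isolate the slow part of the scalar block through its moments. We follow this scheme, but the layer behaves differently from a tube in three ways. There is no confinement along the layer, hence no spectral gap. The scalar block is unstable for some parameters, and its Gaussian energy is not monotone for any $R>0$. Finally, at $R=1$ the effective diffusivity vanishes and the nonlinearity is critical for long times.

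We prove that the layer is nonlinearly stable in three dimensions if and only if $R\le1$, and we determine the long-time behavior in the whole stable range.

We take $S=\nu=1$ and consider
\begin{equation}\label{NS}
\partial_tV+(V\cdot\nabla)V=\Delta V-\nabla P,\qquad \diver V=0,\qquad (x,y,z)\in\R^3 .
\end{equation}
Set
\[
g(y)=\frac{e^{-y^2/2}}{\sqrt{2\pi}},\qquad W(y)=2\int_0^yg,\qquad U=-RW,\qquad \Omega=2Rg .
\]
For $R\ge0$ the Burgers vortex layer is the stationary solution
\[
\overline V=(U(y),-y,z),\qquad \curl\overline V=\Omega(y)e_3 .
\]
Its strength is $\int\Omega\dd y=2R$. Writing $V=\overline V+u$ and $\omega=\curl u$, we obtain
\begin{equation}\label{pert}
\partial_t\omega=\Delta\omega+\curl\big(\overline V\times\omega+u\times\Omega e_3+u\times\omega\big),
\qquad u=\curl(-\Delta)^{-1}\omega .
\end{equation}
We call $z$ the axial variable and write $\omega_h=(\omega_1,\omega_2)$.

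We next specify the perturbations. Across the layer we use the Hilbert space
\[
H=L^2(\R,g^{-1}\dd y),\qquad\text{with norm }\|\cdot\| .
\]
Along the axis we use the space $\W$ of functions
\[
a(z)=\int_\R e^{i\eta z}\mu(\mathrm d\eta),
\]
where $\mu$ is a measure of finite total variation with values in $H^N$ or $\mathbb C$, and $\|a\|_\W$ is this total variation. A Wiener algebra of this type was used for vortex filaments in \cite{BGH}. Let $\wh\omega(k)=\int e^{-ikx}\omega\dd x$. We denote by $\X$ the space of real divergence-free fields $\omega$ for which $\wh\omega$ and $\partial_z\wh\omega$ are continuous from $\R\setminus\{0\}$ to $\W$, and
\[
\|\omega\|_\X=\sup_{k\ne0}\,(1+|k|)^2\big(\|\wh\omega(k)\|_\W+\|\partial_z\wh\omega(k)\|_\W\big)<\infty .
\]
This space contains the smooth divergence-free fields with compact support. It also contains those that have compact support in $(x,y)$ and are periodic in $z$ or independent of $z$. We put
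\[
\Y=L^2\big(\R^2,g(y)^{-1}\dd x\dd y\big),\qquad
\ell(t)=1+\sqrt{(1-R)t}+t^{1/3}\quad(R\le1).
\]
Mild solutions are defined in Section~\ref{sec:exist}.

\begin{theorem}[Sharp Reynolds threshold]\label{thm:main}
\leavevmode

\textup{(i)} There are absolute constants $\delta>0$ and $C\ge1$ with the following property. Let $0\le R\le1$ and $\omega_0\in\X$, with $\eps=\|\omega_0\|_\X\le\delta$. Then \eqref{pert} has a unique global mild solution with datum $\omega_0$. For all $t\ge0$ it satisfies $\|\omega(t)\|_\X\le C\eps$ and
\begin{gather}
\|u(t)\|_{L^\infty(\R^3)}+\sup_{x,z}\|\omega(x,\cdot,z,t)\|\le\frac{C\eps}{\ell(t)},\label{decay}\\
\sup_z\|\omega(\cdot,\cdot,z,t)\|_\Y\le\frac{C\eps}{\sqrt{\ell(t)}},\notag\\
\sup_{x,z}\big(\|\omega_h(x,\cdot,z,t)\|+\|\partial_z\omega(x,\cdot,z,t)\|\big)\le C\eps e^{-t/2}.\notag
\end{gather}

\textup{(ii)} Let $R>1$. There are $\eps_*>0$, times $T_n$, and solutions $\omega^n=f^n(x,y,t)e_3$ of \eqref{pert} with $f^n\in C([0,T_n];\Y)$, such that
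\[
\|\omega^n(0)\|_\X\to0,\qquad \|f^n(T_n)\|_\Y\ge\eps_* .
\]
\end{theorem}

To describe the stable solutions for large times, we introduce the excess strength
\[
\sigma(x,z,t)=\int_\R\omega_3(x,y,z,t)\dd y .
\]
Suppose that $\wh\omega_0$ extends continuously to $k=0$. The divergence constraint then shows that the excess circulation $M=\wh\sigma(0,z,0)$ is independent of $z$.

\begin{theorem}[Asymptotic profile and optimal decay]\label{thm:asymp}
The constant $\delta$ can be chosen so that the following holds for every solution in Theorem~\ref{thm:main}\textup{(i)} such that $\wh\omega_0$ extends continuously to $k=0$. As $t\to\infty$, uniformly in $(x,z)$,
\begin{align*}
t^{1/2}\sigma(t^{1/2}x,z,t)&\longrightarrow\frac{M}{\sqrt{4\pi(1-R^2)}}\exp\Big(-\frac{x^2}{4(1-R^2)}\Big)&&\text{if }R<1,\\
t^{1/3}\sigma(t^{1/3}x,z,t)&\longrightarrow\Sigma_M(x)&&\text{if }R=1 .
\end{align*}
Here $t^{-1/3}\Sigma_M(t^{-1/3}x)$ is the small self-similar solution, constructed in Section~\ref{sec:profile}, of
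\begin{equation}\label{limit}
\partial_t\sigma=-\beta|\partial_x|^3\sigma-\tfrac12\partial_x^2(\sigma^2),\qquad \sigma|_{t=0}=M\delta_0,\qquad \beta=\frac6{\sqrt\pi}.
\end{equation}
If $M\neq0$, the limit is not identically zero. In particular, the rate in \eqref{decay} is optimal for every $R\in[0,1]$.
\end{theorem}

\begin{remark}
The value $R=1$ is not a new prediction, and we claim no priority for the coefficients of the formal long-wave expansion \cite{Neu,BK}. What is proved here is that no other wavenumber, no three-dimensional mode and no nonlinear effect destabilizes the layer for $R\le1$. The estimates are uniform up to the threshold. They switch from the rate $t^{-1/3}$ to the diffusive rate at times of order $(1-R)^{-3}$.
\end{remark}

\begin{remark}
The result is local, and it assumes Gaussian localization of the vorticity across the layer. The space $\W$ is also smaller than the space of bounded continuous functions of $z$ used in \cite{GM,JT}. We do not address large perturbations or the state reached after the instability.
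\end{remark}

The proof has five steps.

\medskip\noindent\textbf{Step 1: The vertical scalar block.}
At wavenumber $k$ we write the vertical vorticity as $mg+\phi$, where $\phi$ has zero integral. For $|k|\le1$ we use the energy
\[
|m|^2+k^2\|\phi\|^2 .
\]
The coupling between $m$ and $\phi$ is then given by one explicit function, whose norm is at most $2(1-|k|/5)$. The energy therefore decreases for all $R\le1$, with no loss as $k\to0$.

\medskip\noindent\textbf{Step 2: Three-dimensional linear stability.}
The horizontal block decays exponentially. It is forced only by axial derivatives, and the strain turns an axial wavenumber $\eta$ into $\eta e^{-t}$. In the other direction, the three-dimensional part of the scalar equation is bounded by the horizontal vorticity. Hence the full evolution obeys the planar bound, uniformly in $\eta$.

\medskip\noindent\textbf{Step 3: Nonlinear stability.}
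The antisymmetry of the Biot--Savart kernel gives two factors of $k$ in the quadratic forcing of $m$. This is exactly enough to close a fixed-point argument against the damping $|k|^3$ available at $R=1$. We use pointwise Fourier weights in the spirit of \cite{BKL}.

\medskip\noindent\textbf{Step 4: The optimal rate.}
We correct $m$ by a multiple of the first moment across the layer. The corrected quantity satisfies a closed equation up to faster decaying errors, and this yields Theorem~\ref{thm:asymp}.

\medskip\noindent\textbf{Step 5: Instability.}
For $R>1$ a scalar dispersion relation produces growing long waves. A variant of the classical argument in \cite[Section~5.1]{He} passes to the nonlinear equation.

\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} contains the Fourier formulation and the smoothing estimates. Section~\ref{sec:linear} treats the linear problem, and Section~\ref{sec:nonlinear} proves Theorem~\ref{thm:main}(i). Theorem~\ref{thm:asymp} is proved in Section~\ref{sec:sharp}, and Theorem~\ref{thm:main}(ii) in Section~\ref{sec:unstable}. Unless stated otherwise, $0\le R\le1$ and $C$ denotes an absolute constant.

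\section{The Fourier formulation and weighted smoothing estimates}\label{sec:prelim}
This section writes \eqref{pert} mode by mode and collects the bounds on the velocity and on short times.

\subsection{The planar blocks and the Biot--Savart law}
The operator $L=\partial_y^2+y\partial_y+1$ is self-adjoint on $H$. The functions $\psi_n=(-\partial_y)^ng/\sqrt{n!}$ form an orthonormal basis, with $L\psi_n=-n\psi_n$ and $\partial_y\psi_n=-\sqrt{n+1}\,\psi_{n+1}$. Hence
\begin{equation}\label{OU}
\|e^{tL}\partial_yf\|\le Ct^{-1/2}e^{-t/2}\|f\| .
\end{equation}
By the Cauchy--Schwarz inequality, $\|y^jf\|_{L^1}\le C_j\|f\|$, with $C_0=C_1=1$.

For $k\ne0$ we write
\[
\kappa=|k|,\qquad \theta=\sgn k,\qquad E_\kappa f=e^{-\kappa|\cdot|}*f .
\]
The planar velocity of a scalar vorticity $f(y)e^{ikx}$ has amplitude
\begin{equation}\label{v}
v[f]=\Big(-\tfrac12\big(\sgn(\cdot)e^{-\kappa|\cdot|}\big)*f,\ -\tfrac{i\theta}2E_\kappa f\Big).
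\end{equation}

We use the coordinate $\zeta=ze^{-t}$, which removes the transport term $z\partial_z$ and does not change the norm of $\W$. The mode $e^{ikx+i\eta\zeta}$ has axial wavenumber $\eta_t=\eta e^{-t}$. On this mode $\nabla=(ik,\partial_y,i\eta_t)$ and $\diver_hG=ikG_1+\partial_yG_2$. With $F=u\times\omega$, equation \eqref{pert} becomes
\begin{equation}\label{system}
\begin{aligned}
\partial_t\omega_h&=(B_k-\eta_t^2)\omega_h+i\eta_t\Omega u_h+(\curl F)_h,\\
\partial_t\omega_3&=(A_k-\eta_t^2)\omega_3-\diver_h(\Omega r)+(\curl F)_3 .
\end{aligned}
\end{equation}
Here $r=u_h-v[\omega_3]$, and the two planar blocks are
\begin{gather*}
B_kq=(L-k^2-ikU)q-(q_1+\Omega q_2,\ 2q_2),\\
A_k=L-k^2+iR\theta\,\T,\qquad \T f=\kappa Wf-Kf,\qquad Kf=yg\,E_\kappa f .
\end{gather*}

\begin{lemma}[Velocity and three-dimensional remainder]\label{lem:BS}
For every mode with $k\ne0$ we have $\|u\|_{L^\infty}\le C\|\omega\|$ and $\|u_3\|_{L^\infty}\le C\|\omega_h\|$. If $\diver\omega=0$, then also
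\[
\|r\|_{L^\infty}\le C\|\omega_h\|,\qquad \|\diver_h(\Omega r)\|\le C(1+|\eta_t|)\|\omega_h\| .
\]
\end{lemma}
\begin{proof}
Let $\rho=(k^2+\eta_t^2)^{1/2}$. Then $u=\curl(E_\rho\omega)/(2\rho)$, and each entry of the kernel is bounded by $\frac12e^{-\rho|y|}$. Since $u_3$ involves only $\omega_h$, we obtain the first two bounds, and also $\rho\|u_3\|_{L^1}\le C\|\omega_h\|$.

If $\diver\omega=0$, then $\curl u=\omega$. Thus $r$ is bounded, $ikr_2=\partial_yr_1$, and $\diver_hr=-i\eta_tu_3$. It follows that
\[
r=\frac1{2\kappa}(ik,\partial_y)E_\kappa(i\eta_tu_3),\qquad
\|r\|_{L^\infty}\le|\eta_t|\,\|u_3\|_{L^1}\le C\|\omega_h\| .
\]
Finally, $\diver_h(\Omega r)=\Omega'r_2-i\eta_t\Omega u_3$, and $g,g'\in H$.
\end{proof}

A linear or bilinear estimate that holds mode by mode, uniformly in the axial wavenumbers, also holds in $\W$. It suffices to integrate it against the total variation of the measures involved. We use this without further comment.

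\subsection{Short-time smoothing}
\begin{lemma}\label{lem:smooth}
Let $\rho\ge\kappa$. On $[0,1]$, let $d(t)\ge\max\{k^2,e^{-2}\rho^2\}$ be continuous, and let $P(t)$ be a strongly continuous family of operators on $H^N$ with $\|P(t)\|\le C_0(1+\rho)$. Suppose that $\|G_0\|\le(1+\rho)b$ and $\|G_1\|\le b$. Then the solution of
\[
\partial_tf=(L-d(t)+P(t))f,\qquad f(0)=G_0+\partial_yG_1,
\]
satisfies $\|f(t)\|\le C(C_0)\,b\,t^{-1/2}e^{-k^2t/2}$ for $0<t\le1$.
\end{lemma}
\begin{proof}
Put $p=(1+C_0)(1+\rho)$ and $\tilde f(t)=f(t)\exp\int_0^td$. Duhamel's formula and \eqref{OU} give
\[
\|\tilde f(t)\|\le Cb(t^{-1/2}+p)+p\int_0^t\|\tilde f(s)\|\dd s .
\]
By Gronwall's inequality, $\|\tilde f(t)\|\le Cb\,t^{-1/2}e^{2p\sqrt t}$ for $t\le1$. One half of $\int_0^td$ absorbs $2p\sqrt t$ up to a constant, and the other half is at least $k^2t/2$.
\end{proof}

The lemma applies to $A_k$ and $B_k$ with $\rho=\kappa$. It applies to the linear part of \eqref{system} with $\rho^2=k^2+\eta^2$, since $\diver_h(\Omega u_h)=\Omega'u_2-i\eta_t\Omega u_3$.

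\section{The planar estimates and three-dimensional linear stability}\label{sec:linear}
This section proves decay for the two planar blocks and then for the coupled system. The decay rate at wavenumber $k$ is measured by
\[
\gamma=\gamma(k)=k^2\min\{1,\,1-R+\kappa\}.
\]
Note that $(1-R)k^2\le\gamma\le k^2$, that $\gamma\ge\kappa^3$ for $\kappa\le1$, and that $\gamma=k^2$ for $\kappa\ge1$.

\subsection{The horizontal block}
\begin{lemma}\label{lem:B}
For $t>0$ and $G\in H$ we have $\|e^{tB_k}\|\le e^{-(4/5+k^2)t}$ and
\[
\|e^{tB_k}(\partial_yG,-ikG)\|\le C(1+t^{-1/2})e^{-4t/5}e^{-\gamma t/5}\|G\| .
\]
\end{lemma}
\begin{proof}
Multiplication by $ikU$ is skew-symmetric, $L\le0$, and $0\le\Omega\le\sqrt{2/\pi}<4/5$. Hence
\[
\Rea\langle B_kq,q\rangle\le-k^2\|q\|^2-\|q_1\|^2-2\|q_2\|^2+\tfrac45\|q_1\|\|q_2\|\le-(\tfrac45+k^2)\|q\|^2 .
\]
The second bound follows from the first and Lemma~\ref{lem:smooth}.
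\end{proof}

\subsection{The scalar block up to the threshold}
We write $f=mg+\phi$, where $m=\int f\dd y$ and $\phi\in H_0=\{\phi\in H:\int\phi\dd y=0\}$. This decomposition is orthogonal. Let $\Pi$ be the projection onto $H_0$, and let $A_k^\perp=\Pi A_k|_{H_0}$. Define
\[
p=E_\kappa g,\qquad j(y)=\int_0^yp,\qquad h=yp-\kappa W .
\]
The function $p$ is even, and $j$ and $h$ are odd. Clearly $\T g=-hg$. Since $yg=-g'$, we have $\int\T f\dd y=\int(\kappa W+p')f\dd y$. Moreover $p''=\kappa^2p-2\kappa g$ and $W'=2g$, so $\kappa W+p'=\kappa^2j$. The equation $\partial_tf=A_kf$ is therefore equivalent to
\begin{equation}\label{mphi}
\dot m=-\kappa^2m+iR\theta\kappa^2\int j\phi\dd y,\qquad
\partial_t\phi=A_k^\perp\phi-iR\theta\,m\,hg .
\end{equation}

We need two bounds on $K$. First, $\|Kf\|\le\|E_\kappa f\|_{L^\infty}$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{K1}
\|K\|^2\le\sup_y\int e^{-2\kappa|y-y'|}g(y')\dd y'\le\min\Big\{1,\frac1{\kappa\sqrt{2\pi}}\Big\}.
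\end{equation}
Second, for $\phi\in H_0$ we may subtract $e^{-\kappa|y|}$ from the kernel of $E_\kappa$. This gives
\begin{equation}\label{K2}
\|K\phi\|\le\kappa\|y\phi\|_{L^1}\le\kappa\|\phi\| .
\end{equation}
For later use we also note that, for $\kappa\le1$ and $R$ in any bounded set,
\begin{equation}\label{small}
\|A_k^\perp-L\|_{H_0\to H_0}+\|(h-y)g\|+\|(j-y)g\|\le C\kappa .
\end{equation}
This follows from \eqref{K2} and $|p(y)-1|\le\kappa(1+|y|)$.

\begin{proposition}[Scalar semigroup]\label{prop:A}
For all $k\ne0$ and $t\ge0$,
\begin{equation}\label{A1}
\|e^{tA_k}\|\le Ce^{-\gamma t/5}.
\end{equation}
If $\kappa\le1$, then moreover
\begin{equation}\label{A2}
\|e^{tA_k}(mg+\phi)\|\le C(|m|+\kappa^2\|\phi\|)e^{-\gamma t/5}+e^{-t}\|\phi\| .
\end{equation}
\end{proposition}
\begin{proof}
Multiplication by $i\kappa W$ is skew-symmetric. For $\kappa\ge1$, \eqref{K1} gives $\|K\|\le2/3$, so $\Rea\langle A_kf,f\rangle\le-\frac13k^2\|f\|^2$. We may thus assume that $\kappa\le1$.

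\smallskip\noindent\emph{1. The zero-mass subspace.}
Let $\phi_e,\phi_o\in H_0$ be the even and odd parts of $\phi\in H_0$. The spectrum of $L$ gives $-\langle L\phi,\phi\rangle\ge2\|\phi_e\|^2+\|\phi_o\|^2$. Since $K$ reverses parity, \eqref{K2} gives
\[
|\langle K\phi,\phi\rangle|\le2\kappa\|\phi_e\|\|\phi_o\|\le\|\phi_e\|^2+\kappa^2\|\phi_o\|^2 .
\]
As $R\le1$, we conclude that
\begin{equation}\label{perp}
\Rea\langle A_k^\perp\phi,\phi\rangle\le-\|\phi\|^2 .
\end{equation}

\smallskip\noindent\emph{2. The coupling function.}
The function $p$ is the convolution of two symmetric decreasing functions, so $0\le p\le p(0)$. The number $p(0)=\int e^{-\kappa|y|}g\dd y$ is a convex function of $\kappa$. It equals $1$ at $\kappa=0$ and is at most $2g(0)<4/5$ at $\kappa=1$. Hence $p(0)\le1-\kappa/5$. For $y\ge0$ we also have $0\le W(y)\le\frac45y$, and therefore
\[
-\tfrac45\kappa y\le j(y)+h(y)\le2p(0)y .
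\]
Since $j+h$ is odd and $\|yg\|=1$, it follows that
\begin{equation}\label{coupling}
\|(j+h)g\|\le2(1-\kappa/5).
\end{equation}

\smallskip\noindent\emph{3. The energy.}
Let $\mathcal E=|m|^2+\kappa^2\|\phi\|^2$ along a solution of \eqref{mphi}. By \eqref{perp} and \eqref{coupling},
\begin{align*}
\frac1{2\kappa^2}\frac{\mathrm d\mathcal E}{\mathrm dt}
&=-|m|^2+\Rea\langle A_k^\perp\phi,\phi\rangle+\Rea\Big(iR\theta\,\overline m\int(j+h)\phi\dd y\Big)\\
&\le-|m|^2-\|\phi\|^2+2R(1-\kappa/5)|m|\,\|\phi\|\\
&\le-(1-R+R\kappa/5)\big(|m|^2+\|\phi\|^2\big).
\end{align*}
We have $1-R+R\kappa/5\ge(1-R+\kappa)/5$, because both sides are affine in $R$ and the inequality holds at $R=0$ and $R=1$. Thus $\dot{\mathcal E}\le-\frac25\gamma\mathcal E$, and $|m(t)|\le e^{-\gamma t/5}\|f(0)\|$. The second equation in \eqref{mphi} and \eqref{perp} now give
\[
\|\phi(t)\|\le e^{-t}\|\phi(0)\|+C\int_0^te^{-(t-s)}|m(s)|\dd s .
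\]
Since $\gamma\le1$, this proves \eqref{A1}.

\smallskip\noindent\emph{4. The refined bound.}
For $\phi\in H_0$ put $\psi(t)=e^{tA_k^\perp}\phi$, so that $\|\psi(t)\|\le e^{-t}\|\phi\|$. By \eqref{mphi},
\[
e^{tA_k}\phi=\psi(t)+iR\theta\kappa^2\int_0^t\Big(\int j\psi(s)\dd y\Big)e^{(t-s)A_k}g\dd s .
\]
Together with \eqref{A1}, this gives \eqref{A2}.
\end{proof}

\begin{corollary}[Response to a flux]\label{cor:flux}
For $\Phi\in H^2:=H\times H$ and $t>0$,
\[
\|e^{tA_k}\diver_h\Phi\|\le Ce^{-\gamma t/10}\Big[\frac{e^{-t/10}}{\sqrt t}\|\Phi\|
+\mathbf 1_{\kappa\le1}\Big(\kappa\Big|\int\Phi_1\dd y\Big|+\kappa^2\|\Phi\|\Big)\Big].
\]
\end{corollary}
\begin{proof}
For $t\le1$ this is Lemma~\ref{lem:smooth}. For $t\ge1$ and $\kappa\ge1$ we combine that lemma at time one with the bound $\|e^{tA_k}\|\le e^{-k^2t/3}$.

Let $\kappa\le1$ and $f(t)=e^{tA_k}\diver_h\Phi$. The initial mass is $ik\int\Phi_1\dd y$, and $|\dot m|\le C\kappa^2\|f\|$ by \eqref{mphi}. Lemma~\ref{lem:smooth} then gives
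\[
\|f(1)\|\le C\|\Phi\|,\qquad |m(1)|\le\kappa\Big|\int\Phi_1\dd y\Big|+C\kappa^2\|\Phi\| .
\]
It remains to apply \eqref{A2} from time one.
\end{proof}

\subsection{Decay of the three-dimensional evolution}
Let $S(t,s)$ be the propagator of \eqref{system} with $F=0$. For each mode it is well defined on $H^3:=H\times H\times H$, since the operator is a bounded perturbation of $L$. The divergence of a solution satisfies the homogeneous equation
\[
\partial_t\diver\omega=(L-1-k^2-\eta_t^2-ikU)\diver\omega .
\]
Hence $S(t,s)$ preserves the divergence constraint, and it maps a curl to a divergence-free field.

\begin{theorem}[Full linear decay]\label{thm:linear}
For $t>s\ge0$, for divergence-free $\omega$ and for arbitrary $F$,
\begin{align*}
\|S(t,s)\omega\|&\le Ce^{-\gamma(t-s)/5}\|\omega\|,\\
\|S(t,s)\curl F\|&\le C\big(1+(t-s)^{-1/2}\big)e^{-\gamma(t-s)/5}\|F\| .
\end{align*}
The constant is independent of $k$, $\eta$ and $R\in[0,1]$.
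\end{theorem}
\begin{proof}
After replacing $\eta$ by $\eta_s$, we may take $s=0$. Set
\[
\tilde\omega(t)=\exp\Big(\frac{\gamma t}5+\int_0^t\eta_\tau^2\dd\tau\Big)S(t,0)\omega .
\]
We apply Duhamel's formula to each line of \eqref{system}. Lemmas~\ref{lem:BS} and~\ref{lem:B} and estimate \eqref{A1} give
\begin{align*}
\|\tilde\omega_h(t)\|&\le e^{-4t/5}\|\omega\|+C\int_0^te^{-4(t-\tau)/5}|\eta_\tau|\,\|\tilde\omega(\tau)\|\dd\tau,\\
\|\tilde\omega_3(t)\|&\le C\|\omega\|+C\int_0^t(1+|\eta_\tau|)\|\tilde\omega_h(\tau)\|\dd\tau .
\end{align*}
The first inequality also bounds $\int_0^t\|\tilde\omega_h\|\dd\tau$ by $C\|\omega\|+C\int_0^t|\eta_\tau|\|\tilde\omega\|\dd\tau$. Therefore
\[
\|\tilde\omega(t)\|\le C\|\omega\|+C\int_0^t|\eta_\tau|\,\|\tilde\omega(\tau)\|\dd\tau,
\]
and so $\|\tilde\omega(t)\|\le C\|\omega\|\exp\big(C|\eta|(1-e^{-t})\big)$. Now $\int_0^t\eta_\tau^2\dd\tau\ge\frac12\eta^2(1-e^{-t})$, and $C|\eta|-\eta^2/2$ is bounded above. This proves the first estimate. The second follows from Lemma~\ref{lem:smooth} for $t\le1$, and from the first estimate for later times.
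\end{proof}

\section{Global mild solutions and nonlinear stability}\label{sec:nonlinear}
This section proves Theorem~\ref{thm:main}(i) by a contraction in a space with pointwise weights in $(k,t)$.

\subsection{The weights and the quadratic term}
Set
\[
\Theta(k,t)=(1+\kappa\ell(t))^{-2}.
\]
In a convolution in $k$, one of the two arguments has modulus at least $\kappa/2$. Hence
\begin{equation}\label{conv}
\Theta*\Theta\le C\ell^{-1}\Theta .
\end{equation}
We also have
\begin{equation}\label{slow}
e^{-\gamma(t-s)/20}\,\Theta(k,s)\le C\Theta(k,t),\qquad 0\le s\le t .
\end{equation}
To see this, put $\tau=t-s$. If $\kappa\le1$, then
\[
\kappa(\ell(t)-\ell(s))\le(\gamma\tau)^{1/2}+(\gamma\tau)^{1/3}.
\]
If $\kappa\ge1$, then $\ell(t)\le\ell(s)\ell(\tau)$ and $\ell(\tau)\le3(1+\gamma\tau)$. In both cases $\Theta(k,s)\le C(1+\gamma\tau)^2\Theta(k,t)$.

Let $\U$ be the Banach space of real divergence-free fields such that, in the coordinate $\zeta$, the functions $\wh\omega$ and $\partial_z\wh\omega$ are continuous from $(\R\setminus\{0\})\times[0,\infty)$ to $\W$, and
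\[
\|\omega\|_\U=\sup_{k,t}\frac{\|\wh\omega\|_\W+e^{t/2}\big(\|\partial_z\wh\omega\|_\W+\|\wh\omega_h\|_\W\big)}{\Theta(k,t)}<\infty .
\]

\begin{lemma}[Quadratic estimates]\label{lem:quad}
Let $\omega,\omega'\in\U$ have velocities $u,u'$, and let $F=\frac12(u\times\omega'+u'\times\omega)$. Then, with $b=C\|\omega\|_\U\|\omega'\|_\U$,
\begin{equation}\label{F}
\begin{gathered}
\|\wh F\|_\W\le b\,\ell^{-1}\Theta,\qquad
\|\partial_z\wh F\|_\W+\|\wh F_3\|_\W\le b\,e^{-t/2}\Theta,\\
\Big\|\int\wh F_2\dd y\Big\|_\W\le b\,(\kappa\ell^{-1}+e^{-t/2})\Theta .
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
The first two bounds follow from Lemma~\ref{lem:BS} and \eqref{conv}. Indeed, every term of $\partial_zF$ contains an axial derivative, and every term of $F_3$ contains a horizontal vorticity.

For the third bound, write
\[
(u\times\omega')_2=u_3\omega_1'-r_1\omega_3'-v_1[\omega_3]\,\omega_3' .
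\]
By Lemma~\ref{lem:BS}, the first two terms contribute at most $be^{-t/2}\Theta$. Let $a$ be a mode of $\omega_3$ with wavenumber $k_1$, and let $a'$ be a mode of $\omega_3'$ with wavenumber $k_2=k-k_1$. Formula \eqref{v} gives
\begin{multline}\label{null}
\int\big(v_1[a]a'+v_1[a']a\big)\dd y\\
=-\frac12\iint\sgn(y-y')\big(e^{-\kappa_1|y-y'|}-e^{-\kappa_2|y-y'|}\big)a(y')a'(y)\dd y\dd y' .
\end{multline}
The difference of exponentials is bounded by $|\kappa_1-\kappa_2|\,|y-y'|$, and $|\kappa_1-\kappa_2|\le\kappa$. So \eqref{null} is at most $\kappa\|a\|\|a'\|$ in modulus. We conclude by \eqref{conv}.
\end{proof}

\subsection{Existence, uniqueness, and stability}\label{sec:exist}
By a \emph{mild solution} we mean a field that has the continuity required in the definition of $\U$, is bounded in $\X$ on bounded time intervals, and satisfies
\begin{equation}\label{mild}
\wh\omega(t)=S(t,0)\wh\omega_0+\int_0^tS(t,s)\curl\wh F(s)\dd s
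\end{equation}
with $F=u\times\omega$. Such a field solves \eqref{pert} in the sense of distributions.

\begin{proposition}\label{prop:forced}
Let $\omega_0\in\X$, and let $F$ be as in Lemma~\ref{lem:quad}. Then the field $\omega$ defined by \eqref{mild} belongs to $\U$, and $\|\omega\|_\U\le Ca$, where $a=\|\omega_0\|_\X+b$.
\end{proposition}
\begin{proof}
Continuity follows from the strong continuity of $S$ on each mode, Theorem~\ref{thm:linear} and dominated convergence. We estimate the three parts of the norm in order. The factor $\exp(-\int\eta_\tau^2\dd\tau)$ is at most one and is dropped.

\smallskip\noindent\emph{1. The axial derivative.}
Since $S$ is a multiplier in $\eta$ and $\partial_z=i\eta e^{-t}$,
\[
\partial_z\wh\omega(t)=e^{-t}S(t,0)\partial_z\wh\omega_0+\int_0^te^{-(t-s)}S(t,s)\curl\partial_z\wh F(s)\dd s .
\]
Theorem~\ref{thm:linear}, \eqref{F} and \eqref{slow} give
\[
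\|\partial_z\wh\omega\|_\W\le Ca\Theta\Big(e^{-t}+\int_0^t\big(1+(t-s)^{-1/2}\big)e^{-(t-s)}e^{-s/2}\dd s\Big)\le Cae^{-t/2}\Theta .
\]

\smallskip\noindent\emph{2. The horizontal vorticity.}
The forcing in the first line of \eqref{system} is
\[
\Omega\,\partial_z\wh u_h+(-\partial_z\wh F_2,\partial_z\wh F_1)+(\partial_y\wh F_3,-ik\wh F_3).
\]
By part 1, Lemma~\ref{lem:BS} and \eqref{F}, the first two terms and $\wh F_3$ are bounded in $\W$ by $Cae^{-t/2}\Theta$. Since $4/5>1/2$, Lemma~\ref{lem:B} and \eqref{slow} yield $\|\wh\omega_h\|_\W\le Cae^{-t/2}\Theta$.

\smallskip\noindent\emph{3. The vertical vorticity.}
The forcing in the second line of \eqref{system} is $\diver_h\wh\Phi$, with $\Phi=(F_2,-F_1)-\Omega r$. By part 2, Lemma~\ref{lem:BS} and \eqref{F},
\[
\|\wh\Phi\|_\W\le Ca\ell^{-1}\Theta,\qquad
\Big\|\int\wh\Phi_1\dd y\Big\|_\W\le Ca(\kappa\ell^{-1}+e^{-t/2})\Theta .
\]
Using \eqref{A1}, Corollary~\ref{cor:flux} and \eqref{slow}, we find
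\[
\|\wh\omega_3\|_\W\le Ca\Theta\Big(1+\mathbf 1_{\kappa\le1}\int_0^te^{-\gamma(t-s)/20}\frac{\kappa^2}{\ell(s)}\dd s\Big).
\]
For $\kappa\le1$ we have $\kappa^2/\ell(s)\le\gamma^{2/3}s^{-1/3}$. The last integral is therefore at most
\[
\int_0^{\gamma t}e^{-(\gamma t-\tau)/20}\tau^{-1/3}\dd\tau\le C .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
By Lemma~\ref{lem:quad} and Proposition~\ref{prop:forced}, equation \eqref{mild} has the form $\omega=\omega^{\rm lin}+\mathcal Q(\omega,\omega)$, where $\|\omega^{\rm lin}\|_\U\le C\eps$ and $\mathcal Q$ is a bounded bilinear map on $\U$. For $\eps\le\delta$ the contraction principle gives a solution with $\|\omega\|_\U\le C\eps$. The stated estimates follow from Lemma~\ref{lem:BS}, Fourier inversion and Plancherel's theorem, since $\int\Theta\dd k+\int\Theta^2\dd k\le C/\ell$.

Let $\omega,\omega'$ be two mild solutions on $[0,T]$ with the same datum, and put
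\[
D(t)=\sup_k(1+\kappa)^2\|\wh\omega(t)-\wh\omega'(t)\|_\W .
\]
Lemma~\ref{lem:BS} and Theorem~\ref{thm:linear} give $D(t)\le C'\int_0^t(t-s)^{-1/2}D(s)\dd s$, where $C'$ depends on $T$ and on the two solutions. As $D$ is bounded, it vanishes.
\end{proof}

\section{The sharp decay for the nonlinear evolution}\label{sec:sharp}
This section derives an effective equation for the excess strength and proves Theorem~\ref{thm:asymp}. Let $\omega$ be the solution constructed above, and put
\[
m=\wh\sigma=\int\wh\omega_3\dd y,\qquad n=\int y\,\wh\omega_3\dd y .
\]
The vertical vorticity satisfies
\begin{equation}\label{vert}
\partial_t\wh\omega_3=(A_k+\partial_z^2)\wh\omega_3+\diver_h\wh\Phi,\qquad \Phi=-v[\omega_3]\,\omega_3+\Phi',
\end{equation}
where $\Phi'=u_3\omega_h-(\Omega+\omega_3)r$. By the previous section,
\[
\|\wh\Phi\|_\W\le C\eps\ell^{-1}\Theta,\qquad \|\wh\Phi'\|_\W\le C\eps e^{-t/2}\Theta .
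\]
Differential equations below are understood mode by mode. The term $\partial_z^2$ enters Duhamel's formula through the multiplier $J(t,s)=\exp(-\int_s^t\eta_\tau^2\dd\tau)$. This is a contraction on $\W$ that fixes the functions independent of $z$.

Errors will be measured by
\[
\Theta_1=\ell^{-1/2}(1+\kappa\ell)^{-3/2}.
\]
Directly from the definitions,
\begin{equation}\label{Theta1}
\big(\min\{\kappa,1\}+\ell^{-1}\big)\Theta\le2\Theta_1,\qquad
\Theta*\Theta_1\le C\ell^{-1}\Theta_1,\qquad
\int\Theta_1\dd k\le C\ell^{-3/2}.
\end{equation}

\subsection{First moments and the effective equation}
\begin{lemma}[Transverse profile]\label{lem:slave}
The function $\chi=\wh\omega_3-m(g-iR\theta yg)$ satisfies $\|\chi\|_\W\le C\eps\Theta_1$.
\end{lemma}
\begin{proof}
For $\kappa\ge1$ this follows from $\|\chi\|_\W\le C\eps\Theta$. Let $\kappa\le1$. The function $\chi$ takes values in $H_0$, and $L(yg)=-yg$. Hence \eqref{mphi}, \eqref{small} and \eqref{vert} give
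\[
\partial_t\chi=(L+\partial_z^2)\chi+\partial_y\wh\Phi_2+G,\qquad
\|G\|_\W\le C\kappa\big(\|\wh\omega_3\|_\W+\|\wh\Phi\|_\W\big),
\]
with $G$ taking values in $H_0$. By \eqref{OU} and the bound $L\le-1$ on $H_0$,
\[
\|\chi(t)\|_\W\le C\eps e^{-t}+C\eps\int_0^t\frac{e^{-(t-s)/2}}{\sqrt{t-s}}\big(\kappa+\ell(s)^{-1}\big)\Theta(k,s)\dd s .
\]
Since $\ell(t)\le\ell(s)\ell(t-s)$, the right side is at most $C\eps(\kappa+\ell(t)^{-1})\Theta(k,t)$. We conclude by \eqref{Theta1}.
\end{proof}

\begin{lemma}[Effective equation]\label{lem:eff}
For $\kappa\le1$, the function $\tilde m=m+iR\theta\kappa^2n$ satisfies
\begin{gather}
\partial_t\tilde m=\partial_z^2\tilde m-\big((1-R^2)\kappa^2+\beta R^2\kappa^3\big)\tilde m+\frac R2\kappa^2\,\wh{\sigma^2}+\mathcal R,\label{eff}\\
\|\mathcal R\|_\W\le C\eps\big(\kappa^3\Theta_1+\kappa^2\ell^{-1}\Theta_1+\kappa e^{-t/2}\big).\label{err}
\end{gather}
\end{lemma}
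\begin{proof}
Write $f=\wh\omega_3$. Integrating \eqref{vert} against $1$ and $y$ gives
\begin{align*}
(\partial_t-\partial_z^2)m&=-\kappa^2m+iR\theta\kappa^2\int jf+ik\int\wh\Phi_1,\\
(\partial_t-\partial_z^2)n&=-(1+\kappa^2)n+iR\theta\int y\T f+ik\int y\wh\Phi_1-\int\wh\Phi_2 ,
\end{align*}
where all integrals are in $y$.

\smallskip\noindent\emph{1. The linear terms.}
Expanding $e^{-\kappa|y-y'|}$ to first order, we find
\[
\int jf=n-\kappa\int j_1f+O(\kappa^2\|f\|),\qquad
\int y\T f=-m+\kappa\int j_2f+O(\kappa^2\|f\|).
\]
Here $j_1(y)=\int_0^y|\cdot|*g$ is odd, and $j_2=yW+|\cdot|*(y^2g)$ is even. The terms $\pm iR\theta\kappa^2n$ cancel in the equation for $\tilde m$, which reads
\begin{multline}\label{mt}
(\partial_t-\partial_z^2)\tilde m=-(1-R^2)\kappa^2m-\kappa^3\int(iR\theta j_1+R^2j_2)f\\
+ik\int\wh\Phi_1-iR\theta\kappa^2\int\wh\Phi_2+O\big(\kappa^4\|f\|+\kappa^3\|\wh\Phi\|\big).
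\end{multline}
By Lemma~\ref{lem:slave} we may replace $f$ by $m(g-iR\theta yg)$ in the cubic term. By parity, that term becomes $-R^2\kappa^3m\int(yj_1+j_2)g$.

Let $Y,Y'$ be independent standard Gaussian variables. Then
\[
\int yj_1g=\mathbb E|Y-Y'|=\frac2{\sqrt\pi},\qquad
\int yWg=2\int g^2=\frac1{\sqrt\pi}.
\]
Since $Y+Y'$ and $Y-Y'$ are independent,
\[
\mathbb E\big(Y^2|Y-Y'|\big)=\tfrac14\big(2\,\mathbb E|Y-Y'|+\mathbb E|Y-Y'|^3\big)=\frac3{\sqrt\pi}.
\]
The sum of these three numbers is $\beta$. Replacing $m$ by $\tilde m$ in the linear terms costs $O(\kappa^4\|f\|)$.

\smallskip\noindent\emph{2. The quadratic terms.}
The contribution of $\Phi'$ is $O(\eps\kappa e^{-t/2})$. For the rest, consider two modes with wavenumbers $k_1+k_2=k$, masses $m_1,m_2$ and first moments $n_1,n_2$. For $d\ge0$,
\[
|e^{-\kappa_1d}-e^{-\kappa_2d}+(\kappa_1-\kappa_2)d|\le\kappa\,d(1+d)\big(\min\{\kappa_1,1\}+\min\{\kappa_2,1\}\big).
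\]
By \eqref{null}, the leading symmetrized contribution of the pair to $\int\wh\Phi_1$ is thus
\[
-\tfrac14(\kappa_1-\kappa_2)(m_1n_2-n_1m_2).
\]
We replace $n_i$ by $-iR\theta_im_i$, using Lemma~\ref{lem:slave}. Since $(\kappa_1-\kappa_2)(\theta_1-\theta_2)=k(1-\theta_1\theta_2)$, the pair contributes
\[
\tfrac R4\kappa^2(1-\theta_1\theta_2)m_1m_2\qquad\text{to }\ ik\int\wh\Phi_1 .
\]
Similarly, by \eqref{v}, its leading symmetrized contribution to $\int\wh\Phi_2$ is $\frac i4(\theta_1+\theta_2)m_1m_2$. Since $\theta(\theta_1+\theta_2)=1+\theta_1\theta_2$, the pair contributes
\[
\tfrac R4\kappa^2(1+\theta_1\theta_2)m_1m_2\qquad\text{to }\ -iR\theta\kappa^2\int\wh\Phi_2 .
\]
The sum is $\frac R2\kappa^2m_1m_2$, which integrates to $\frac R2\kappa^2\wh{\sigma^2}$. By \eqref{Theta1}, the errors in these replacements are bounded by $C\eps^2\kappa^2\,\Theta*\Theta_1\le C\eps\kappa^2\ell^{-1}\Theta_1$. The error terms in \eqref{mt} also obey \eqref{err}, again by \eqref{Theta1}.
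\end{proof}

\subsection{The limiting profiles}\label{sec:profile}
In Fourier variables, the integral form of \eqref{limit} is
\begin{equation}\label{mu}
\mu(k,t)=Me^{-\beta\kappa^3t}+\frac{\kappa^2}{4\pi}\int_0^te^{-\beta\kappa^3(t-s)}(\mu*\mu)(k,s)\dd s .
\end{equation}
We have $\kappa^2e^{-\beta\kappa^3\tau}\le C\tau^{-2/3}$ and $\int_0^t(t-s)^{-2/3}s^{-2/3}\dd s=Ct^{-1/3}$. The bilinear term is therefore bounded for the norm $\sup_tt^{1/3}\|\mu(t)\|_{L^1}$. For small $|M|$ there is a unique solution in a fixed small ball, and its norm is at most $C|M|$.

The equation and the norm are invariant under $\mu(k,t)\mapsto\mu(k/\lambda,\lambda^3t)$. By uniqueness, $\mu(k,t)=\wh\Sigma_M(kt^{1/3})$ with $\wh\Sigma_M\in L^1$. Moreover,
\[
\Sigma_M(0)=\frac M{2\pi}\int e^{-\beta\kappa^3}\dd k+O(M^2),
\]
which is nonzero for small $M\neq0$.

\begin{proof}[Proof of Theorem~\ref{thm:asymp}]
We have $|M|\le\eps$, and $\tilde m(k,0)\to M$ in $\W$ as $k\to0$. By \eqref{Theta1},
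\begin{equation}\label{tails}
\int_{\kappa\ge1}\|m\|_\W\dd k+\int_{\kappa\le1}\|m-\tilde m\|_\W\dd k\le C\ell^{-3/2}.
\end{equation}
By Fourier inversion, it suffices to compare $m$ with the expected profile in $L^1(\mathrm dk;\W)$, with an error $o(1/\ell)$.

\smallskip\noindent\emph{1. The case $R<1$.}
Here constants may depend on $R$, and $\ell(t)$ is comparable to $(1+t)^{1/2}$. We treat the cubic and quadratic terms in \eqref{eff} as errors. The total error is then at most $C(\kappa^2\Theta_1+\kappa e^{-t/2})$. Duhamel's formula and \eqref{Theta1} give
\begin{multline*}
\int_{\kappa\le1}\big\|\tilde m(t)-e^{-(1-R^2)k^2t}J(t,0)\tilde m(0)\big\|_\W\dd k\\
\le C\int_0^t\frac{(1+s)^{-3/4}}{1+t-s}\dd s=o(t^{-1/2}).
\end{multline*}
Since $\|J(t,0)\tilde m(k,0)-M\|_\W\le\|\tilde m(k,0)-M\|_\W$, dominated convergence allows us to replace $J(t,0)\tilde m(0)$ by $M$, with an error $o(t^{-1/2})$. Together with \eqref{tails}, this proves the first limit.

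\smallskip\noindent\emph{2. The case $R=1$.}
Now $\ell(t)$ is comparable to $(1+t)^{1/3}$. By \eqref{err}, the Duhamel integral of $\mathcal R$ in \eqref{eff} is bounded in $L^1(\{\kappa\le1\};\W)$ by
\[
C\int_0^t\Big(\frac{(1+s)^{-1/2}}{1+t-s}+\frac{(1+s)^{-5/6}}{(1+t-s)^{2/3}}\Big)\dd s=o(t^{-1/3}).
\]
The initial term is handled as in part 1. Also $\int_{\kappa\ge1}|\mu|\dd k=o(t^{-1/3})$, because $\wh\Sigma_M\in L^1$.

Put $D(t)=t^{1/3}\int\|m-\mu\|_\W\dd k$, which is bounded. We subtract \eqref{mu} from the integral form of \eqref{eff}, and use \eqref{tails} and the fact that $J$ fixes $\mu*\mu$. This gives
\[
D(t)\le o(1)+C\eps\int_0^1(1-\tau)^{-2/3}\tau^{-2/3}D(\tau t)\dd\tau .
\]
By Fatou's lemma, $\limsup_{t\to\infty}D\le C\eps\limsup_{t\to\infty}D$. Hence $D(t)\to0$ if $\delta$ is small, which is the second limit.

Finally, $|\sigma(x,z,t)|\le\|\omega(x,\cdot,z,t)\|$. Any small datum $\varphi(x)g(y)e_3$ with $\varphi\in C_c^\infty$ and $\int\varphi\ne0$ therefore attains the rate in \eqref{decay}.
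\end{proof}

\section{The instability above the threshold}\label{sec:unstable}
This section proves Theorem~\ref{thm:main}(ii). We fix $R>1$, and constants may depend on $R$. Formulas \eqref{mphi}--\eqref{small} and Lemma~\ref{lem:smooth} remain valid.

\begin{lemma}[Growing long waves]\label{lem:eig}
For small $k>0$, the operator $A_k$ has an eigenvalue $\lambda=(R^2-1)k^2+O(k^3)$.
\end{lemma}
\begin{proof}
By \eqref{small}, $\lambda-A_k^\perp$ is invertible on $H_0$ for $|\lambda|\le1/2$ and small $k$. Its inverse differs from $(-L)^{-1}$ by $O(k+|\lambda|)$. By \eqref{mphi}, the function $g-iR(\lambda-A_k^\perp)^{-1}(hg)$ is an eigenfunction of $A_k$ with eigenvalue $\lambda$ if
\[
\frac\lambda{k^2}=-1+R^2\int j\,(\lambda-A_k^\perp)^{-1}(hg)\dd y .
\]
The right side is holomorphic in $\lambda$. It equals $R^2-1+O(k+|\lambda|)$, since $(-L)^{-1}(yg)=yg$. Rouch\'e's theorem in the variable $\lambda/k^2$ gives the eigenvalue.
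\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
For $\omega=f(x,y,t)e_3$, equation \eqref{pert} reduces to
\begin{equation}\label{planar}
\partial_tf=Af-\diver_h(v[f]f),
\end{equation}
where $A$ acts as $A_k$ at wavenumber $k$.

\smallskip\noindent\emph{1. The growth bound.}
Let $\Lambda$ be the supremum of the real parts of the eigenvalues of all the $A_k$. By \eqref{K1}, $\Rea\langle A_kf,f\rangle\le(R-k^2)\|f\|^2$. Together with Lemma~\ref{lem:eig}, this gives $0<\Lambda\le R$.

The bounded operator $A_k-L$ is norm continuous in $k>0$. As $k\downarrow0$ it converges to $f\mapsto-iR(\int f)\,yg$, and the limit of $A_k$ has the same spectrum as $L$. All these operators have compact resolvent and generate analytic semigroups, so their growth bounds are at most $\Lambda$. Thus for each $k_1\in[0,\sqrt R\,]$ there is $t_1>0$ with $\|e^{t_1A_{k_1}}\|<e^{5\Lambda t_1/4}$, and this inequality persists for nearby $k$.

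A finite covering, the energy bound for $k^2\ge R$, and complex conjugation for $k<0$ now give
\[
\|e^{tA_k}\|\le Ce^{5\Lambda t/4}\qquad\text{for all }k\ne0,\ t\ge0 .
\]
By \eqref{v} and the Cauchy--Schwarz inequality, the Fourier transform of $v[f]f'$ is bounded in $H^2$ by $C\|f\|_\Y\|f'\|_\Y$, uniformly in $k$. Lemma~\ref{lem:smooth} and integration in $k$ therefore give
\begin{equation}\label{bil}
\|e^{tA}\diver_h(v[f]f')\|_\Y\le C(1+t^{-3/4})e^{5\Lambda t/4}\|f\|_\Y\|f'\|_\Y .
\end{equation}

\smallskip\noindent\emph{2. A growing wave packet.}
Choose $k_0>0$ and an eigenvalue $\lambda_0$ of $A_{k_0}$ with $\Rea\lambda_0>4\Lambda/5$, with eigenfunction $\psi$. Let $P_k$ be the Riesz projection of $A_k$ for a small circle around $\lambda_0$ contained in $\{\Rea\lambda>4\Lambda/5\}$. For $k$ near $k_0$, the projection is continuous in $k$. The contour integral shows that the inverse of $e^{tA_k}$ on its range has norm at most $Ce^{-4\Lambda t/5}$.

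Let $\varphi$ be a smooth cutoff supported near $k_0$, with $\varphi(k_0)=1$. Define a real function $f_*$ by $\wh f_*(k)=\varphi(k)P_k\psi$ for $k>0$. Then $f_*e_3\in\X$, and
\[
a(t):=\|e^{tA}f_*\|_\Y\ge c\,e^{4\Lambda t/5}
\]
for some $c>0$. The continuous function $a(t)e^{-3\Lambda t/4}$ tends to infinity. Hence there are $T_n\to\infty$ such that its maximum over $[0,T_n]$ is attained at $T_n$.

\smallskip\noindent\emph{3. The nonlinear solution.}
For $\eps_*>0$, take the datum $f^n(0)=2\eps_*f_*/a(T_n)$. Then $f^n(0)e_3\to0$ in $\X$. On $C([0,T_n];\Y)$ we use the norm
\[
\sup_{t\le T_n}e^{3\Lambda(T_n-t)/4}\|f(t)\|_\Y .
\]
The linear solution has norm $2\eps_*$, attained at $t=T_n$. Since $3/2>5/4$,
\[
\int_0^t\big(1+(t-s)^{-3/4}\big)e^{5\Lambda(t-s)/4}e^{-3\Lambda(T_n-s)/2}\dd s\le Ce^{-3\Lambda(T_n-t)/2}.
\]
By \eqref{bil}, the Duhamel term of \eqref{planar} is a bilinear map whose norm is bounded independently of $n$. For $\eps_*$ small and independent of $n$, the contraction principle gives a solution $f^n$ within distance $C\eps_*^2$ of the linear one. Therefore
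\[
\|f^n(T_n)\|_\Y\ge2\eps_*-C\eps_*^2\ge\eps_* .\qedhere
\]
\end{proof}

\end{document}
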